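# Improved upper bounds for perfect $k$-hashing for every $k\ge 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_k$ be the largest asymptotic rate of a perfect $k$-hash code. We prove $R_4\le 0.2773$, $R_5\le 0.1427$ and $R_6\le 0.07234$. The best previous bounds were $0.31579$, $0.16894$ and $0.08475$. We also prove $R_k\le(1-k^{-2})\,k!/k^{k-1}$ for every $k\geq4$. Previous relative improvements on the Fredman–Komlós bound $k!/k^{k-1}$ were exponentially small in $k$. Our results improve the best known upper bound for every $k\ge4$.

## 1. Introduction

Logarithms $\log$ are to base 2, and $h$ is the binary entropy function. A set $C\subseteq[k]^n$ is a *$k$-hash code* if any $k$ distinct words of $C$ take $k$ distinct values in some coordinate. Let $R_k$ be the limit superior, as $n\to\infty$, of the largest value of $\frac1n\log|C|$.

### Previous results

Fredman and Komlós [FK] proved
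$$R_k\le\alpha_k:=k!/k^{k-1}.$$
For $k=4$ this was improved by Arıkan [Ar], and then to $6/19$ by Dalai, Guruswami and Radhakrishnan [DGR]. Guruswami and Riazanov [GR] proved $R_k<\alpha_k$ for all $k\ge5$. Costa and Dalai [CD] made that bound explicit for all $k$, and obtained $R_5\le0.1697$ and $R_6\le0.0875$. The best bounds for $5\le k\le8$ are due to Della Fiore, Costa and Dalai [DCD]. See [LS, §1.1] for a recent account.

A useful benchmark is
$$B_k=\left(\frac1{\alpha_k}+\frac1{\log\frac{k}{k-3}}\right)^{-1}.$$
The bounds of [DGR], [GR] and [CD] are all at least $B_k$. The inequality $R_k\le B_k$ for all $k\ge4$ is part of Conjecture 1 in [DCD′]. The relative saving $1-B_k/\alpha_k$ is $e^{-k+O(\log k)}$.

### New results

**Theorem 1.** *For $4\le k\le 9$, $R_k$ is at most the number in the last column.*

| $k$ | $\alpha_k$ | best previous bound | $B_k$ | **new bound** |
|---|---|---|---|---|
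| 4 | 0.37500 | $6/19\approx0.31579$ [DGR] | 0.31579 | **0.2773** |
| 5 | 0.19200 | 0.16894 [DCD] | 0.16765 | **0.1427** |
| 6 | 0.09259 | $R_6<5/59\approx0.08475$ [DCD] | 0.08475 | **0.07234** |
| 7 | 0.04284 | 0.04090 [DCD] | 0.04068 | **0.03546** |
| 8 | 0.01923 | 0.01889 [DCD] | 0.01870 | **0.01675** |
| 9 | 0.00843 | between $B_9$ and $\alpha_9$ [GR, CD] | 0.00831 | **0.00765** |

**Theorem 2.** *For every $k\ge4$ and $T\ge0$,*
$$R_k\le\alpha_k\left(e^{-T}+\frac{k^2T^2}{6\ln2}\right).\tag{1}$$
*Moreover, $R_k\le(1-k^{-2})\,\alpha_k$ for every $k\ge4$.*

**Corollary 3.** *$R_k<B_k$ for every $k\ge4$.*

*Proof.* For $k\le9$ use Theorem 1. For $k\ge10$ we have $k^3\alpha_k\le10^3\alpha_{10}<4$ and $\log\frac k{k-3}>4/k$. Hence $1-B_k/\alpha_k<k\alpha_k/4<k^{-2}$, and Theorem 2 applies. ∎

We obtain nothing new for $k=3$.

### Method

As in earlier work, we choose $k-2$ codewords and apply Hansel's lemma to the others. There are two new ingredients.

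The first is an exponential-moment inequality for matrices with zero diagonal and few negative eigenvalues (Lemma 5). It replaces Jensen's inequality in the proof of Hansel's lemma. Its proof uses a discrete form of Eldan's stochastic localization [El].

The second is the choice of the $k-2$ codewords. We take a random centre and $k-3$ independent neighbours of it, drawn from the Markov kernel of the "pretty good measurement". Alrabiah and Guruswami [AG] introduced this measurement as a tool for rate–distance bounds; see [ABCR] for constant-composition codes. Those bounds concern pairs of words. To control $k-2$ words at once we prove a harmonic-mean inequality for the kernel (Lemma 9). The idea of applying Hansel's lemma to nearby codewords goes back to Arıkan [Ar].

Besides standard linear algebra and probability, we use two published facts.

* **Data processing** for the sandwiched Rényi divergence of order 2 [FL]. For density matrices with $\operatorname{supp}\rho\subseteq\operatorname{supp}\sigma$, put $Q(\rho,\sigma)=\operatorname{tr}(\sigma^{-1/2}\rho\,\sigma^{-1/2}\rho)$, with inverses taken on the support. Then $Q(\mathcal E\rho,\mathcal E\sigma)\le Q(\rho,\sigma)$ for every completely positive trace-preserving map $\mathcal E$.
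* The inequality $h(p)\le2\sqrt{p(1-p)}$ for $0\le p\le1$; see [To].

## 2. Hansel's lemma and an exponential-moment inequality

Given $k-2$ words, call a coordinate *live* if their symbols there are pairwise distinct. In a live coordinate exactly two symbols are *missing*. The following is a weighted form of Hansel's lemma [Ha, Kö, Ni].

**Lemma 4.** *Fix $k-2$ distinct words of a $k$-hash code $C$. For each live coordinate $i$, let $p_i$ be a positive probability vector on the two missing symbols. Put*
$$\lambda(y)=\sum_{i\text{ live},\ y_i\text{ missing}}\log\frac1{p_i(y_i)} .$$
*Then $\sum_{y\in C}2^{-\lambda(y)}\le k-1$.*

*Proof.* Independently in each live coordinate $i$, keep one missing symbol, chosen according to $p_i$, and forbid the other. A word $y$ avoids all forbidden symbols with probability $2^{-\lambda(y)}$.

Suppose two words other than the fixed ones avoid all forbidden symbols. Together with the fixed words they form $k$ words that no coordinate separates, which is impossible. So at most $k-1$ words avoid all forbidden symbols. Take expectations. ∎

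**Lemma 5.** *Let $D$ be a symmetric matrix indexed by a finite set $V$, with nonnegative entries and zero diagonal. Suppose $D$ has at most $N$ negative eigenvalues, counted with multiplicity. For a probability vector $\nu$ on $V$ write $d(\nu)=\sum_{x,y}\nu(x)\nu(y)D(x,y)$. Then for every probability vector $\mu$ and every $T\ge0$,*
$$-\ln\sum_{x,y}\mu(x)\mu(y)e^{-D(x,y)}\le e^{-T}d(\mu)+\frac{NT^2}2 .$$

The case $T=0$ is Jensen's inequality. Applying the lemma to $(\ln 2)D$ gives the form we use:
$$-\log\sum_{x,y}\mu(x)\mu(y)2^{-D(x,y)}\le e^{-T}d(\mu)+\frac{NT^2}{2\ln2}.\tag{2}$$

*Proof.* Write $\nu(\varphi)=\sum_x\nu(x)\varphi(x)$, and fix $\varepsilon>0$. We define a random sequence $(\nu_j,t_j)$ starting at $(\mu,0)$. It stops when $t_j=T$ or $d(\nu_j)=0$.

*One step.* Suppose the process has not stopped at time $j$. On $L^2(\nu_j)$ consider the quadratic form
$$\mathcal B(g)=\sum_{x,y}\nu_j(x)\nu_j(y)g(x)g(y)D(x,y).$$
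It has at most $N$ negative eigenvalues. Its trace is $\sum_x\nu_j(x)D(x,x)=0$, and $\mathcal B(1)=d(\nu_j)$. So its restriction to the functions of mean zero has trace $-d(\nu_j)<0$.

Let $g_1,\dots,g_{N_j}$ be orthonormal eigenfunctions for all the negative eigenvalues of this restriction, extended by zero outside the support of $\nu_j$. Then
$$1\le N_j\le N,\qquad \sum_l\mathcal B(g_l)\le-d(\nu_j).\tag{3}$$
Let $\varepsilon_j$ be the largest number such that
$$\varepsilon_j\le\varepsilon,\qquad \varepsilon_j\max_l\|g_l\|_\infty\le1,\qquad \tau_j:=\varepsilon_j^2/N_j\le T-t_j .$$
Choose $H_j$ uniformly among the $2N_j$ functions $\pm\varepsilon_jg_l$, and set
$$\nu_{j+1}=(1+H_j)\nu_j,\qquad t_{j+1}=t_j+\tau_j.$$
After stopping put $H_j=0$ and $\varepsilon_j=\tau_j=0$. Then $(\nu_j)$ is a martingale of probability vectors. Let $\mathbb E_j$ denote expectation given $H_0,\dots,H_{j-1}$. These functions determine $t_{j+1}$.

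*The process stops almost surely.* At most $NT/\varepsilon^2$ steps have $\varepsilon_j=\varepsilon$, and at most one step has $\tau_j=T-t_j$. In every other step the support of $\nu_j$ shrinks with conditional probability at least $1/(2N)$. The support never grows, so almost surely there are finitely many steps. Let $\nu_*$ be the final vector.

We now use three nonnegative supermartingales. In each case Fatou's lemma lets us pass to the final value.

*(a)* By (3), $\mathbb E_jd(\nu_{j+1})=d(\nu_j)+\tau_j\sum_l\mathcal B(g_l)\le(1-\tau_j)d(\nu_j)$. So $e^{t_j}d(\nu_j)$ is a supermartingale. By the stopping rule its final value is $e^Td(\nu_*)$. Hence
$$\mathbb E\,d(\nu_*)\le e^{-T}d(\mu).\tag{4}$$

*(b)* For any function $\varphi$, Bessel's inequality gives
$$\mathbb E_j\,\nu_{j+1}(\varphi)^2=\nu_j(\varphi)^2+\tau_j\sum_l\nu_j(\varphi g_l)^2\le\nu_j(\varphi)^2+\tau_j\nu_j(\varphi^2).$$
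So $\nu_j(\varphi)^2+(T-t_j)\nu_j(\varphi^2)$ is a supermartingale. Apply this from time $j+1$ onwards with $\varphi=H_j$:
$$\mathbb E_{j+1}\,\nu_*(H_j)^2\le\varepsilon_j^4+(T-t_{j+1})\big(\varepsilon_j^2+\nu_j(H_j^3)\big).$$
The cubic term vanishes on averaging over the sign of $H_j$. Since $\varepsilon_j^2\le N\tau_j$, we get
$$\mathbb E\sum_j\nu_*(H_j)^2\le N\,\mathbb E\sum_j\tau_j(\varepsilon^2+T-t_{j+1})\le N\Big(\varepsilon^2T+\frac{T^2}2\Big).\tag{5}$$

*(c)* Put $A_j(x,y)=\sum_{i<j}H_i(x)H_i(y)$, with final value $A_*(x,y)$. The average of $(1+H_j(x))(1+H_j(y))$ over the sign of $H_j$ is $1+H_j(x)H_j(y)\le e^{H_j(x)H_j(y)}$. So $\nu_j(x)\nu_j(y)e^{-A_j(x,y)}$ is a supermartingale for all $x,y$. Using this and then Jensen's inequality twice,
$$\sum_{x,y}\mu(x)\mu(y)e^{-D(x,y)}\ \ge\ \mathbb E\sum_{x,y}\nu_*(x)\nu_*(y)e^{-D(x,y)-A_*(x,y)}\ \ge\ \exp\Big(-\mathbb E\,d(\nu_*)-\mathbb E\sum_j\nu_*(H_j)^2\Big).$$
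Insert (4) and (5), and let $\varepsilon\to0$. ∎

## 3. Proof of Theorem 2

Let $C\subseteq[k]^n$ be a $k$-hash code of size $M>k^2$. For a tuple $Z$ of $k-3$ codewords, define:

* $L_Z$, the number of coordinates in which the words of $Z$ have pairwise distinct symbols;
* $D_Z(x,y)$, for $x,y\in C$, the number of coordinates in which the $k-1$ words $Z,x,y$ have pairwise distinct symbols;
* $d_Z$, the average entry of $D_Z$.

The matrix $D_Z$ is symmetric and nonnegative, with zero diagonal. It is a sum of $L_Z$ matrices of the form $U(J-I)U^{\mathsf T}$. Here $J-I$ is the adjacency matrix of a triangle, and the columns of $U$ are the indicators of the three symbols unused by $Z$ in the coordinate concerned. Each summand has at most two negative eigenvalues, so $D_Z$ has at most $2L_Z$.

Suppose the words of $Z$ are distinct. For $x\notin Z$, Lemma 4 with $p_i=(\frac12,\frac12)$ gives $\sum_y2^{-D_Z(x,y)}\le k-1$. For each of the $k-3$ words $x\in Z$ this sum is $M$. So the average of $2^{-D_Z}$ is at most $2k/M$, and (2) gives
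$$\log\frac M{2k}\le e^{-T}d_Z+\frac{L_ZT^2}{\ln2}.\tag{6}$$

Now choose the words of $Z$ independently and uniformly from $C$. By Maclaurin's inequality, the probability that $j$ independent samples from a distribution on $[k]$ are distinct is largest for the uniform distribution. Hence
$$\mathbb E\,d_Z\le n\alpha_k,\qquad \mathbb E\,L_Z\le\frac{n\,k!}{6k^{k-3}}=\frac{nk^2\alpha_k}6 .$$
The right side of (6) is always nonnegative, and the words of $Z$ are distinct with probability at least $1-k^2/M$. Therefore
$$\Big(1-\frac{k^2}M\Big)\log\frac M{2k}\le n\alpha_k\Big(e^{-T}+\frac{k^2T^2}{6\ln2}\Big),$$
which proves (1).

Take $T=3\ln2/k^2$. The bracket in (1) equals $e^{-T}+T/2\le1-\frac T2(1-T)$. For $k\ge8$ we have $\frac T2(1-T)\ge1.039\cdot0.967\,k^{-2}>k^{-2}$. For $4\le k\le7$ the last assertion of Theorem 2 follows from Theorem 1, which is proved independently below. ∎

## 4. The bound behind Theorem 1

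From now on $r=k-1$ and $m=k-3$. For $0<w<r/k$ define
$$\chi=\chi(w)=h(w)+w\log r,\qquad c=\frac{\big(\sqrt{1-w}+\sqrt{rw}\big)^2}{k},\qquad F=\frac{(k-1)!}{k}\Big(\frac{1-c}{r}\Big)^{m}.$$
For $4\le k\le 7$, call $w$ *admissible* if it is the value in the table below. For $k\ge8$, call $w$ admissible if $0<w\le1/\big(r(k-2)^2\big)$.

**Theorem 6.** *For $k\ge4$, admissible $w$ and $T\ge0$,*
$$R_k\le\max\Big\{\chi,\ \ e^{-T}F+\frac{rT^2}{2\ln2}\Big\}.$$

Theorem 1 follows by substituting the following admissible values. The last four columns are rounded to six decimals.

| $k$ | $w$ | $T$ | $c$ | $F$ | $\chi$ | $e^{-T}F+\frac{rT^2}{2\ln 2}$ |
|---|---|---|---|---|---|---|
| 4 | 0.0354 | 0.062 | 0.427732 | 0.286134 | 0.276896 | 0.277251 |
| 5 | 0.015 | 0.024 | 0.306242 | 0.144390 | 0.142361 | 0.142628 |
| 6 | 0.00657 | 0.010 | 0.231263 | 0.072686 | 0.072334 | 0.072324 |
| 7 | 0.00284 | 0.004 | 0.182129 | 0.035511 | 0.035459 | 0.035439 |
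| 8 | 0.0012 | 0.002 | 0.148799 | 0.016750 | 0.016742 | 0.016737 |
| 9 | 0.00049 | 0 | 0.125402 | 0.007649 | 0.007564 | 0.007649 |

The rest of the paper proves Theorem 6. We may assume $R_k>\chi$. Fix $R$ with $\chi<R<R_k$. We first remove very rare symbols, as in [Ar, DGR].

**Lemma 7.** *There are $k$-hash codes $C\subseteq[k]^n$, with $n$ arbitrarily large and $|C|\ge2^{Rn}$, in which every symbol has frequency at least $1-2^{-\chi}$ in every coordinate.*

*Proof.* Start with a $k$-hash code of large length $n_0$ and size at least $2^{Rn_0}$. While some symbol has frequency below $1-2^{-\chi}$ in some coordinate, delete the words using it there, and then delete that coordinate.

After $j$ steps at least $2^{Rn_0-\chi j}\ge2^{(R-\chi)n_0}\ge k$ words remain. The deleted coordinate separated no $k$ of the remaining words. So these words stay distinct and still form a $k$-hash code. The final code has length $n=n_0-j$ and size at least $2^{Rn}$. Also $k^n\ge2^{(R-\chi)n_0}$, so $n\to\infty$ with $n_0$. ∎

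Fix such a code $C$ and put $M=|C|$. Asymptotic notation refers to $n\to\infty$.

## 5. A Markov kernel on the code

Let $e_1,\dots,e_k$ be the standard basis of $\mathbb R^k$, and let $\mathbf 1$ be the all-ones vector. Put
$$\phi_0=\frac{\mathbf 1}{\sqrt k},\qquad \phi_a=\sqrt{\frac kr}\Big(e_a-\frac{\mathbf 1}k\Big),\qquad \psi_a=\sqrt{1-w}\,\phi_0+\sqrt w\,\phi_a\qquad(a\in[k]).$$
The $\psi_a$ are linearly independent unit vectors. Their pairwise inner products equal
$$s=1-wk/r\in(0,1).$$
For $x\in C$ let $\psi_x=\psi_{x_1}\otimes\dots\otimes\psi_{x_n}$, and let $\Psi$ be the matrix with these columns. Define
$$K=(\Psi^{\mathsf T}\Psi)^{1/2},\qquad P(x,y)=K(x,y)^2 .$$
The matrix $K$ is positive definite, and $K^2$ has unit diagonal. So $P$ is a symmetric stochastic matrix with positive diagonal.

Let $X^0$ be uniform on $C$. Given $X^0$, let $X^1,\dots,X^m$ be independent with law $P(X^0,\cdot)$. These are our $k-2$ words. We first show that they are usually distinct.

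**Lemma 8.** *There are $\delta=o(1)$ and $C'\subseteq C$ with $|C'|\ge(1-\delta)M$ such that, for every $x\in C'$,*
$$\Pr[X^0,\dots,X^m\text{ are distinct}\mid X^0=x]\ge1-k^2\delta .$$

*Proof.* Choose $w'\in(w,r/k)$ with $\chi(w')<R$. Extend $\phi_0$ to an orthonormal basis of $\mathbb R^k$. Let $\Pi$ be the orthogonal projection onto the span of the basis tensors having at most $w'n$ factors different from $\phi_0$. Then $\operatorname{rank}\Pi\le2^{n\chi(w')}=o(M)$. For every $x$,
$$\|(I-\Pi)\psi_x\|^2=\Pr[\mathrm{Bin}(n,w)>w'n]=o(1).$$
The trace norm $\|\cdot\|_1$ is at most the Frobenius norm times the square root of the rank. Thus
$$\operatorname{tr}K=\|\Psi\|_1\le\|\Pi\Psi\|_1+\|(I-\Pi)\Psi\|_1\le\sqrt{M\operatorname{rank}\Pi}+o(M)=o(M).$$
Put $\delta=(\operatorname{tr}K/M)^{1/2}$ and $C'=\{x:K(x,x)\le\delta\}$. Markov's inequality gives $|C'|\ge(1-\delta)M$.

For $x\in C'$ and any $y$ we have $P(x,y)\le K(x,x)K(y,y)\le\delta$. So, given $X^0=x$, any two of the words coincide with probability at most $\delta$. ∎

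For the rest of this section and all of Section 6, fix a coordinate $i$. Let $f_a\in(0,1)$ be the frequency of the symbol $a$ in this coordinate, and put
$$q_a(x)=\sum_{y:\ y_i=a}P(x,y).$$
Given $X^0=x$, the symbols $X^1_i,\dots,X^m_i$ are independent with law $q(x)$.

We need an upper bound on the mean of $(1-q_a(x))^m$ over the words with $x_i=a$. This function is convex in $q_a$, so a lower bound on the arithmetic mean of $q_a$ does not suffice. We bound the harmonic mean instead.

**Lemma 9.** *Let $\Delta=\big(s+\frac{1-s}r-s^2\big)^{1/2}>0$, and define*
$$\Omega(t)=\frac{s^2}{\big(\Delta+\sqrt{t/(1-t)}\big)^2}\qquad(0<t<1).$$
*Then $\Omega(1/k)=(1-c)/c$, and for every symbol $a$,*
$$\mathbb E\Big[\frac1{q_a(X^0)}\ \Big|\ X^0_i=a\Big]\le1+\Omega(f_a).$$

*Proof.* Put $t=f_a$ and $C_a=\{x\in C:x_i=a\}$. For $x\in C_a$ let $g(x)=1/q_a(x)$, which is finite because $P(x,x)>0$. Let $G=\sum_{x\in C_a}g(x)$. Since $P$ is symmetric and nonnegative,
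$$\sum_{x,y\in C_a}P(x,y)g(x)g(y)\le\sum_{x,y\in C_a}P(x,y)\frac{g(x)^2+g(y)^2}2=\sum_{x\in C_a}g(x)^2q_a(x)=G.$$
Consider the density matrices
$$\sigma=\frac1M\Psi\Psi^{\mathsf T},\qquad\rho=\frac1G\sum_{x\in C_a}g(x)\psi_x\psi_x^{\mathsf T}.$$
The singular value decomposition gives $\Psi^{\mathsf T}(\Psi\Psi^{\mathsf T})^{-1/2}\Psi=K$. Hence $\psi_x^{\mathsf T}\sigma^{-1/2}\psi_y=\sqrt M\,K(x,y)$, and
$$Q(\rho,\sigma)=\frac M{G^2}\sum_{x,y\in C_a}P(x,y)g(x)g(y)\le\frac MG .$$

Trace out all tensor factors except the $i$-th. Then average over conjugation by the permutations of $[k]$ that fix $a$. This map is completely positive and trace preserving. It sends $\rho$ to $\psi_a\psi_a^{\mathsf T}$, and $\sigma$ to
$$\sigma_t=t\,\psi_a\psi_a^{\mathsf T}+\frac{1-t}r\sum_{b\ne a}\psi_b\psi_b^{\mathsf T}.$$
By data processing, $M/G\ge(\psi_a^{\mathsf T}\sigma_t^{-1/2}\psi_a)^2$. The expectation in the lemma is $G/(tM)$. So it suffices to prove
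$$t\,\big(\psi_a^{\mathsf T}\sigma_t^{-1/2}\psi_a\big)^2=\frac1{1+\Omega(t)}.\tag{7}$$

Let $\bar\psi=\frac1r\sum_{b\ne a}\psi_b$. Then $\langle\psi_a,\bar\psi\rangle=s$ and $\|\bar\psi\|^2=s^2+\Delta^2$. The vectors $\psi_b-\bar\psi$, for $b\neq a$, are orthogonal to both $\psi_a$ and $\bar\psi$. So the plane spanned by $\psi_a$ and $\bar\psi$ is invariant under $\sigma_t$. On this plane $\sigma_t=LL^{\mathsf T}$, where $L$ has columns $\sqrt t\,\psi_a$ and $\sqrt{1-t}\,\bar\psi$.

The $2\times2$ matrix $\Gamma=L^{\mathsf T}L$ has trace $t+(1-t)(s^2+\Delta^2)$ and determinant $t(1-t)\Delta^2$. Its square root is
$$\Gamma^{1/2}=\frac{\Gamma+\sqrt{\det\Gamma}\,I}{\sqrt{\operatorname{tr}\Gamma+2\sqrt{\det\Gamma}}}.$$
With $p=\sqrt t+\Delta\sqrt{1-t}$, we obtain
$$t\,\psi_a^{\mathsf T}\sigma_t^{-1/2}\psi_a=(\Gamma^{1/2})_{11}=\frac{\sqrt t\,p}{\sqrt{p^2+(1-t)s^2}} .$$
This proves (7) for every $t\in(0,1)$.

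Finally, $\sigma_{1/k}$ has eigenvalue $1-w$ on $\phi_0$ and eigenvalue $w/r$ on $\phi_0^\perp$. So at $t=1/k$ the left side of (7) equals $c$, which gives $\Omega(1/k)=(1-c)/c$. ∎

Define
$$\theta=mc,\qquad\eta=\frac{r^{-1/2}}{\Delta+r^{-1/2}}\in(0,1),\qquad\gamma=\theta\eta=\frac{m\sqrt{c(1-c)}}{s\sqrt r},\qquad\kappa=1-\frac{k\gamma}r .$$
The second formula for $\gamma$ follows from $\Omega(1/k)=(1-c)/c$.

For admissible $w$ we have $\theta\le r/k$. For $k\le7$ this can be read from the table. For $k\ge8$ it follows from $kc\le(1+\frac1{k-2})^2\le\frac{k-1}{k-3}$. Hence $0<\gamma<\theta<1$ and $\kappa\ge0$. We also need the following values.

| $k$ | $\gamma$ | $\kappa$ |
|---|---|---|
| 5 | $0.469<\gamma<0.470$ | $\kappa>0.412$ |
| 6 | $0.570<\gamma<0.571$ | $\kappa>0.31$ |
| 7 | $0.632<\gamma<0.633$ | $\kappa>0.26$ |

Normalize the frequencies by
$$u_a=kf_a,\qquad v_a=\frac{k-u_a}r,\qquad \omega_a=u_a^{1-\gamma}v_a^{\gamma}.$$
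All three equal 1 when $f$ is uniform, and always $\sum_au_a=k$.

**Lemma 10.** *For every symbol $a$,*
$$f_a\,\mathbb E\big[(1-q_a(X^0))^m\mid X_i^0=a\big]\le\frac{(1-c)^m}k\,\omega_a .$$

*Proof.* Put $\zeta=\sqrt{f_a/(1-f_a)}$ and $\zeta_0=r^{-1/2}$, so that $(\zeta/\zeta_0)^2=u_a/v_a$. The weighted AM–GM inequality gives $\Delta+\zeta\ge(\Delta+\zeta_0)(\zeta/\zeta_0)^\eta$. By Lemma 9,
$$\mathbb E\Big[\frac{1-q_a(X^0)}{q_a(X^0)}\ \Big|\ X_i^0=a\Big]\le\Omega(f_a)\le\frac{1-c}c\Big(\frac{v_a}{u_a}\Big)^\eta .$$
The function $q^\theta(1-q)^{m-\theta}$ on $[0,1]$ is largest at $q=\theta/m=c$. Equivalently,
$$(1-q)^m\le(1-c)^m\Big(\frac c{1-c}\cdot\frac{1-q}q\Big)^\theta\qquad(0<q\le 1).$$
Since $\theta\le1$, Jensen's inequality bounds the conditional expectation in the lemma by $(1-c)^m(v_a/u_a)^\gamma$. Multiply by $f_a=u_a/k$. ∎

## 6. The contribution of one coordinate

If coordinate $i$ is live for $X^0,\dots,X^m$, with missing symbols $b,b'$, put
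$$W_i=(f_b+f_{b'})\,h\Big(\frac{f_b}{f_b+f_{b'}}\Big).$$
Otherwise put $W_i=0$.

**Proposition 11.** $\mathbb E\,W_i\le F$.

To handle non-uniform frequencies we need two elementary inequalities. Set
$$\beta=1\ \ (k=5),\qquad\beta=0.3\ \ (k=6),\qquad\beta=0.2\ \ (k=7),\qquad\beta=0\ \ (k\ge8).$$

**Lemma 12.** *Let $k\ge5$. For $z\in\mathbb R^r$ and $q\in\mathbb R_{\ge0}^r$ put*
$$S(z,q)=\sum_{b\ne b'}z_bz_{b'}\prod_{j\ne b,b'}q_j,\qquad \mathcal N(z)=\|z\|^2+\beta\sum_j(z_j-\bar z)^2,$$
*where the first sum is over ordered pairs and $\bar z$ is the mean of the $z_j$. Then*
$$S(z,q)\le(r-1)\Big(\frac{\sum_jq_j}r\Big)^{r-2}\mathcal N(z).$$

*Proof.* By homogeneity assume $\sum_jq_j=r$. Let $\Lambda$ be the maximum of $S/\mathcal N$ over such $q$ and all $z\neq0$. Choose a maximizer for which $q$ has the fewest nonzero entries. We claim that these entries are equal. The argument is a variant of the two-coordinate smoothing in [CD].

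Suppose $q_1\ne q_2$ are both positive. Keep $z_1+z_2$ and $q_1+q_2$ fixed, and multiply both $z_1-z_2$ and $q_1-q_2$ by a parameter $\tau$. Then $S-\Lambda\mathcal N$ is an even polynomial in $\tau$ of degree at most 2. It has a local maximum, equal to zero, at $\tau=1$. So it vanishes identically. Increasing $\tau$ until $q_1$ or $q_2$ becomes zero keeps $z\ne0$, and contradicts the choice of maximizer. This proves the claim.

If $q$ has three or more zeros then $S=0$. Three cases remain.

*No zeros.* Here $S=(\sum_jz_j)^2-\|z\|^2\le(r-1)\|z\|^2$.

*One zero, say $q_1=0$.* Put $Z=z_2+\dots+z_r$ and $E_1=(\frac r{r-1})^{r-2}$. Then
$$S=2E_1z_1Z\le E_1\sqrt{r-1}\,\|z\|^2.$$
For $r\ge5$ we have $E_1\le\sqrt{r-1}$, which suffices. Indeed, for $r=5,6,7,8$ the values of $E_1$ are below $1.96,\ 2.08,\ 2.17,\ 2.23$, and for $r\ge9$ we have $E_1<e<\sqrt8$.

For $r=4$ we have $S=\frac{32}9z_1Z$. Using $\|z\|^2\ge z_1^2+Z^2/3$,
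$$3\mathcal N(z)=6\|z\|^2-\tfrac34(z_1+Z)^2\ge\tfrac{21}4z_1^2+\tfrac54Z^2-\tfrac32z_1Z\ge\tfrac{\sqrt{105}-3}2\,|z_1Z|\ge\tfrac{32}9|z_1Z| .$$

*Two zeros, say $q_1=q_2=0$.* Put $E_2=(\frac r{r-2})^{r-2}$. Then $S=2E_2z_1z_2\le\frac12E_2(z_1+z_2)^2$. Split $z$ and $e_1+e_2$ into their components along and orthogonal to the all-ones vector. Cauchy–Schwarz gives
$$S\le E_2\Big(\frac2r+\frac{1-2/r}{1+\beta}\Big)\mathcal N(z).$$
For $r=4,5,6$ the coefficient of $\mathcal N(z)$ is $3$, $\frac{1400}{351}$ and $\frac92$ respectively. For $r=7,8$ it is below 6. For $r\ge9$ it is below $e^2<8$. In every case it is at most $r-1$. ∎

**Lemma 13.** *Put $z_a=\sqrt{u_a}$. If $k\ge5$, then*
$$\sum_a\omega_a\Big(k-u_a+\beta\sum_{b\ne a}(z_b-1)^2\Big)\le rk.\tag{8}$$
*If $k=4$, then $u_a\le2$ for all $a$, and $\sum_a\omega_a(2-u_a)\le4$.*

*Proof.* Let $\ell_a=(1-\gamma)u_a+\gamma v_a=1+\kappa(u_a-1)$. Then $0\le\omega_a\le\ell_a$ and $\sum_a\ell_a=k$.

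For $k=4$, Lemma 7 gives $f_a>1/6$ for all $a$. Hence $f_a<1/2$, that is, $u_a<2$. Therefore
$$\sum_a\omega_a(2-u_a)\le\sum_a\ell_a(2-u_a)=4-\kappa\sum_a(u_a-1)^2\le4 .$$

Let $k\ge5$ and $\gamma'=\min(\gamma,1-\gamma)$. We use the refined Young inequality [KM]
$$\omega_a\le\ell_a-\gamma'(\sqrt{u_a}-\sqrt{v_a})^2.$$
For $\gamma\le\frac12$ this is AM–GM applied to $(1-2\gamma)u_a+2\gamma\sqrt{u_av_a}$, and the other case is symmetric. Since $1-v_a=(u_a-1)/r$,
$$\sqrt{u_a}-\sqrt{v_a}=(z_a-1)\xi_a,\qquad\text{where }\ \xi_a=1+\frac{1+z_a}{r(1+\sqrt{v_a})}\ge1 .$$
We also have
$$\sum_a\ell_a(k-u_a)=rk-\kappa\sum_a(u_a-1)^2,\qquad\sum_{a\ne b}\omega_a\le k-\ell_b.$$
So the left side of (8) is at most $rk-\sum_a(z_a-1)^2J_a$, where
$$J_a=\kappa(1+z_a)^2+\gamma'(k-u_a)\xi_a^2-\beta(k-\ell_a).$$
It remains to check that $J_a\ge0$.

For $k\ge6$ we have $\kappa\ge\beta$ and $\gamma'\ge\beta$. Thus $J_a\ge\beta u_a+\beta(k-u_a)-\beta k=0$.

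For $k=5$, Lemma 7 gives $f_a>0.093$, so $z_a>0.68$ and $\sqrt{v_a}<1.1$. Hence $\xi_a\ge1.2$, and
$$\begin{aligned}J_a&=2\kappa z_a(1+z_a)+\gamma(5-z_a^2)\xi_a^2-4\\&\ge0.824\,z_a(1+z_a)+0.469\cdot1.44\,(5-z_a^2)-4\\&=0.14864\,z_a^2+0.824\,z_a-0.6232 .\end{aligned}$$
The last expression is increasing for $z_a\geq 0$ and exceeds $0.005$ at $z_a=0.68$. ∎

*Proof of Proposition 11.* First let $k=4$, so $m=1$. We use $h\le1$, the symmetry of $P$, and then Lemmas 10 and 13:
$$\begin{aligned}\mathbb E\,W_i&\le\mathbb E\big[\mathbf 1_{X^0_i\ne X^1_i}\,(1-f_{X^0_i}-f_{X^1_i})\big]\\&=\sum_a(1-2f_a)\,f_a\,\mathbb E[1-q_a(X^0)\mid X_i^0=a]\\&\le\frac{1-c}8\sum_a\omega_a(2-u_a)\le\frac{1-c}2=F .\end{aligned}$$

Now let $k\ge5$. When the missing symbols are $b,b'$, we have $W_i\le2\sqrt{f_bf_{b'}}=2z_bz_{b'}/k$. Condition on $X^0=x$ with $x_i=a$. For distinct $b,b'\neq a$, the coordinate is live with missing set $\{b,b'\}$ with probability $m!\prod_{j\ne a,b,b'}q_j(x)$.

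Apply Lemma 12 to the $r$ symbols other than $a$, noting that $r-2=m$. The sum of squared deviations from the mean is at most the sum of squared deviations from 1. Hence
$$\mathbb E[W_i\mid X^0=x]\le\frac{(k-2)!}k\Big(\frac{1-q_a(x)}r\Big)^m\Big(k-u_a+\beta\sum_{b\ne a}(z_b-1)^2\Big).$$
Average over $x$, and apply Lemmas 10 and 13:
$$\mathbb E\,W_i\le\frac{(k-2)!}{k^2}\Big(\frac{1-c}r\Big)^m\,rk=F.\qquad∎$$

## 7. Proof of Theorem 6

For the random words $X^0,\dots,X^m$, define $\lambda(y)\geq 0$ as in Lemma 4. In each live coordinate take $p_i$ proportional to the frequencies of the two missing symbols. Then $\frac1M\sum_{y\in C}\lambda(y)=\sum_iW_i$, so Proposition 11 gives
$$\mathbb E\,\frac1M\sum_{y\in C}\lambda(y)\le nF.\tag{9}$$
Let $C'$ and $\delta$ be as in Lemma 8. For $x,y\in C'$ define
$$D_0(x,y)=\mathbb E\big[\lambda(y)\ \big|\ X^0=x,\ \text{and }X^0,\dots,X^m\text{ are distinct}\big].$$
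This matrix has four properties.

1. It is nonnegative. Its diagonal is zero, because a symbol of $X^0$ is never missing.
2. By Lemma 4 and Jensen's inequality, $\sum_{y\in C'}2^{-D_0(x,y)}\le r$ for every $x\in C'$.
3. By (9) and Lemma 8, its average entry is at most $(1-\delta)^{-2}(1-k^2\delta)^{-1}nF=(1+o(1))nF$.
4. Each row has the form $y\mapsto\sum_ia_i(y_i)$ for some functions $a_i:[k]\to\mathbb R$. So its rank is at most $rn+1$.

Put $D=\frac12(D_0+D_0^{\mathsf T})$. The quadratic form of $D$ vanishes on $\ker D_0$, so $D$ has at most $rn+1$ negative eigenvalues. By convexity, the average of $2^{-D}$ is at most the average of $2^{-D_0}$, which is at most $r/|C'|$. Apply (2) with $\mu$ uniform on $C'$:
$$\log\frac{|C'|}r\le(1+o(1))\,e^{-T}nF+\frac{(rn+1)T^2}{2\ln2}.$$
Since $|C'|\ge(1-\delta)2^{Rn}$, dividing by $n$ and letting $n\to\infty$ gives
$$R\le e^{-T}F+\frac{rT^2}{2\ln2}.$$
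This holds for every $R\in(\chi,R_k)$. Theorem 6 follows, and with it Theorem 1 and the remaining cases of Theorem 2. ∎
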